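\documentclass[11pt,a4paper]{article}
\usepackage[total={5.8in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ex}{\mathbb E}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lra}{$\ell_0$-\textsc{Low Rank Approximation}}

\title{An EPTAS for $\ell_0$-Low Rank Approximation\\ with a Nearly Optimal Exponent}
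\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \lra, one changes as few entries of a matrix as possible so that its rank over the reals becomes at most $k$. The previous best $(1+\eps)$-approximation takes time $n^{2^{\poly(k/\eps)}}$, where $n$ is the larger dimension. We give a randomized $(1+\eps)$-approximation whose running time is nearly linear in the number of entries, plus
\[
2^{\widetilde O(k^2/\eps^2+k^3/\eps)}\,n^{1+o(1)} .
\]
It samples a submatrix of size $\poly(k\log n/\eps)$, and solves this small instance by treating the vectors of a few columns as real unknowns.

We also prove that both terms of the exponent are necessary. Under the randomized Exponential Time Hypothesis, the exponent is optimal up to polylogarithmic factors whenever $k\ge2$ and $\eps\le 1/\polylog(k/\eps)$.
\end{abstract}

\section{Introduction}
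Low rank approximation asks for a matrix $B$ of rank at most $k$ that is close to a given $n_R\times n_C$ matrix $A$. Let $n=\max(n_R,n_C)$. The singular value decomposition solves the problem for the Frobenius norm. For entrywise $\ell_p$ norms and bounded integer inputs, approximation schemes running in time $n^{\poly(k/\eps)}$ are known for $0<p<2$~\cite{BBB} and for even $p>2$~\cite{ABH}.

This paper concerns \lra, where $B$ is real and the objective $\|A-B\|_0$ counts the entries in which the two matrices disagree. Its optimum $\OPT$ is the rigidity of $A$ at rank $k$. Bringmann, Kolev and Woodruff~\cite{BKW} gave a $\poly(k)$-approximation in time $n^{O(k)}$. Cohen-Addad, Fan, Ghoshal, Lee, de Mesmay, Newman and Wang~\cite{CFG} obtained the first PTAS, which runs in time $n^{2^{\poly(k/\eps)}}\poly(\tau)$ on entries of bitsize $\tau$. They singled out its doubly exponential, non-fixed-parameter dependence on $k$ and $\eps$ as their main open question. Fixed-parameter schemes were known for binary variants~\cite{BBB,FGL}. Fan~\cite{Fan} recently gave one, with an unspecified dependence on the parameters, for the related problem of repairing Euclidean distances. To our knowledge, the bound of~\cite{CFG} has remained the best for \lra.

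We show that the parameter dependence is governed by
\[
E=\frac{k^2}{\eps^2}+\frac{k^3}{\eps}.
\]
Throughout, $0<\eps\le1/2$, logarithms are binary, and $\widetilde O$ hides powers of $\log(k/\eps)$.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
There is a randomized algorithm that, with probability at least $2/3$, computes a $(1+\eps)$-approximation to \lra\ in time
\[
\Big(n_Rn_C\,\poly(k\log n)+2^{O(E\log^2(k/\eps))}\,n^{1+o(1)}\Big)\poly(\tau).
\]
\end{restatable}

The input is rational and time is measured in bit operations. The output is a factorization $B=UW^T$ with real algebraic entries, as in~\cite{CFG}. Without randomness, we still remove one exponential from their bound.

\begin{restatable}{theorem}{thmdet}\label{thm:det}
There is a deterministic $(1+\eps)$-approximation for \lra\ that runs in time $n^{\widetilde O(k^5/\eps^2)}\poly(\tau)$.
\end{restatable}

Our last result matches the exponent of Theorem~\ref{thm:main}.

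\begin{restatable}{theorem}{thmhard}\label{thm:hard}
There is a constant $c$ with the following property. Let $k\ge2$ and $1/\eps\ge\log^c(k/\eps)$. Then 3SAT with at most $E/\log^c(k/\eps)$ clauses reduces, in randomized time $\poly(k/\eps)$, to approximating the optimum of \lra\ with rank $k$ within a factor $1+\eps$.
\end{restatable}

The randomized Exponential Time Hypothesis states that 3SAT with $M$ clauses has no bounded-error algorithm running in time $2^{o(M)}$~\cite{IPZ}. It therefore rules out time $2^{o(E/\log^c(k/\eps))}\poly(n,\tau)$. This holds even if $k\geq2$ is fixed, where the optimal exponent is $\widetilde\Theta(1/\eps^2)$. It also holds for $\eps=k^{-\gamma}$ with any fixed rational $\gamma>0$, where the optimal exponent is $\widetilde\Theta(k^{2+2\gamma}+k^{3+\gamma})$.

Theorem~\ref{thm:hard} does not cover constant $\eps$, and we do not know whether $k^3$ is needed there. We also leave open the derandomization of Theorem~\ref{thm:main}.

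\subsection{Techniques}
As in~\cite{CFG}, we assign vectors $u_i,w_j\in\R^k$ to the rows and columns, and view each entry as a constraint $\ip{u_i}{w_j}=A_{ij}$.

\subsubsection{Small instances}
The usual scheme for dense constraint satisfaction guesses the values of a few sampled variables and lets the others respond~\cite{GGR}. Real vectors cannot be guessed. However, the responses depend only on the signs of explicit polynomials in the sampled vectors, and sign conditions can be enumerated. Real unknowns for a small sample or sketch also appear in~\cite{RSW,CFG,Fan}.

To reach the exponent $E$, we use two samples. A first sample of $\widetilde O(k/\eps)$ columns is too small to tell a row which vector to take, but it gives the row a short list containing a good one. These columns carry $\widetilde O(k^2/\eps)$ real unknowns, and each unknown costs $\widetilde O(k)$ in the exponent. A second sample of $\widetilde O(k/\eps^2)$ rows is large enough to determine good column vectors. Each of these rows needs only $\widetilde O(k)$ bits to name an element of its list. The analysis of both samples adapts strength-based sparsification of graphs, codes and matroids~\cite{BK96,Kar,KPS,Qua}.

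\subsubsection{Efficient approximation scheme: Theorem~\ref{thm:main}}
We shrink the matrix by sensitivity sampling~\cite{LS}, first on the columns and then on the rows. Sensitivities are bounded by repeated halving, in the manner of the column selection algorithms of~\cite{CGK,BKW}. We do not need the sample to preserve the cost of every solution. It suffices to preserve the solutions in which the rows respond to a few columns, and counting sign conditions shows that these have few distinct cost vectors.

\subsubsection{Hardness: Theorem~\ref{thm:hard}}
Each row stores about $k$ bits of a satisfying assignment, and the columns must check that paired rows agree. One column can compare $1/\eps^2$ pairs through a random signed sum, because such a sum has magnitude about $1/\eps$. This gives $k/\eps^2$ rows and the first term of $E$. For the second term, a row compresses its bits into one real fingerprint. A group of $k$ pairs then shares a vector of $k$ fingerprints, which the columns check through an error-correcting code. This gives $k^2/\eps$ rows.

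\section{Preliminaries}\label{sec:prelim}

\paragraph{Weighted instances.} We allow positive integer row weights $\rho_i$ and column weights $\omega_j$. Then $\cost(U,W)=\sum_{i,j}\rho_i\omega_j[\ip{u_i}{w_j}\ne A_{ij}]$, and $\cost(U)=\min_W\cost(U,W)$. For any vector $\omega$ and index set $P$, we write $\omega(P)=\sum_{j\in P}\omega_j$.

\paragraph{Linear equations.} Fix vectors $v_j\in\R^k$ with weights $\omega_j$. A \emph{target} $a$ defines the equations $\ip u{v_j}=a_j$, and $\err(u)$ is the weight of those that $u$ violates. A \emph{label} is a set $I$ of indices whose vectors are independent. Its \emph{basic solution} is $V_I^T(V_IV_I^T)^{-1}a_I$, where $V_I$ has rows $v_j$, $j\in I$; the empty label gives $0$.

For every $u$ and every index set $S$, some basic solution with label in $S$ satisfies all equations of $S$ that $u$ satisfies: take a maximal independent subset of these equations. Hence the error on a weighted list $S$ is minimized by a basic solution with label in $S$. The first such solution, in a fixed order of the labels, is the \emph{best response} to $S$. The same observation shows that $s$ affine equations on an $r$-dimensional space have at most $(s+1)^r$ patterns of satisfied equations.

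To compare $u$ with a reference vector $y$, let $Z=\{j:\ip{u-y}{v_j}\neq0\}$. Let $P^+$ be the set of equations satisfied by $y$ but not $u$, and $P^-$ the set satisfied by $u$ but not $y$. These are disjoint subsets of $Z$, and $\err(u)-\err(y)=\omega(P^+)-\omega(P^-)$. Since $\omega(Z)\le\err(u)+\err(y)$,
\begin{equation}\label{eq:compare}
\omega(P^+)-\omega(P^-)\le\tfrac\eps3\,\omega(Z)\quad\Longrightarrow\quad\err(u)\le(1+\eps)\,\err(y).
\end{equation}

\paragraph{Sign conditions.} We use the following result of real algebraic geometry.

\begin{theorem}[{\cite[Chapter~13]{BPR}}]\label{thm:signs}
A family of $s$ polynomials of degree at most $d\geq 2$ in $v$ variables realizes at most $(sd)^{O(v)}$ sign vectors on $\R^v$. If the coefficients are integers of bitsize $\tau$, one can compute a real univariate representation of a point realizing each sign vector, in total time $(sd)^{O(v)}\poly(\tau)$.
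\end{theorem}

The coordinates of such a point lie in one number field $\Q(\zeta)$, where arithmetic and zero tests take time polynomial in the size of the representation. All later numbers are obtained from these coordinates and the input by a constant number of rounds of linear algebra in dimension $O(k)$. Their sizes thus remain polynomial.

\section{An approximation scheme for small instances}\label{sec:small}

\begin{proposition}\label{prop:small}
Let $N\ge k/\eps$ bound the dimensions of a weighted instance and the logarithm of its total weight. A $(1+\eps)^2$-approximation can be computed deterministically in time $2^{O(E\log^2N)}\poly(\tau)$.
\end{proposition}

The proof rests on the existence of the following two samples.

\begin{lemma}\label{lem:samples}
Consider at most $N$ vectors $v_j\in\R^k$ with positive integer weights of total $\Omega$, and at most $N$ targets, each with a reference vector $y$. Assume $N\geq2$.
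\begin{enumerate}[(a)]
\item There is a set of $s=O(k\log N/\eps)$ indices such that, for each target, any $u$ that satisfies all equations in the set satisfied by $y$ has $\err(u)\le(1+\eps)\err(y)$.
\item There is a list of $t=O(k\log N/\eps^2)$ indices, weighted by powers of two in $[1,2\Omega]$, such that, for each target, any minimizer $u$ of the error on the list has $\err(u)\le(1+\eps)\err(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the zero vectors, which never belong to $Z$.

\paragraph{Strengths.} Let $x$ maximize $\sum_j\omega_j\log x_j$ over the convex hull of the indicator vectors of the bases of $\{v_j\}$; this is the lexicographically optimal base of Fujishige~\cite{Fuj}. All $x_j$ are positive, and $\sum_jx_j\le k$. Write $x$ as a convex combination, with positive coefficients, of a family $\mathcal B$ of at most $N+1$ bases. Put $\lambda_j=\omega_j/x_j$.

By first-order optimality, every $B\in\mathcal B$ has maximum $\lambda$-weight among all bases, namely $\sum_j\lambda_jx_j\le\Omega$. In particular $1\le\lambda_j\le\Omega$. By basis exchange, $B\cap F$ spans $F$ for every \emph{level set} $F=\{j:\lambda_j\ge\theta\}$. So if $Z\cap F$ is nonempty, it meets every $B\in\mathcal B$, and
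\begin{equation}\label{eq:one}
x(Z\cap F)\ge1.
\end{equation}

\paragraph{Counting.} For an integer $\alpha\ge1$, we claim that there are $N^{O(\alpha)}$ triples $(Z\cap F,P^+\cap F,P^-\cap F)$ with $\lfloor x(Z\cap F)\rfloor=\alpha$, over all targets, level sets and vectors $u$. By averaging, some $B\in\mathcal B$ has $|B\cap Z\cap F|\le\alpha$. The vector $(\ip{u-y}{v_j})_{j\in F}$ is a linear function of its coordinates in $B\cap F$. It therefore lies in a space of dimension at most $\alpha$ that is specified by $F$, $B$ and $B\cap Z\cap F$. Given the target, the triple is determined by the pattern of $2N$ affine equations on this space. The claim follows.

\paragraph{Sampling.} Round $\lambda_j$ up to a power of two $\mu_j$, and put $\pi_j=\omega_j/\mu_j\in(x_j/2,x_j]$. Let $\xi_j$ be independent Poisson variables with means $L\pi_j$. List $j$ exactly $\xi_j$ times, with weight $\mu_j$, and put $\hat\omega_j=\xi_j\mu_j/L$. With probability at least $3/4$, the list has length at most $4Lk$.

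A Poisson variable of mean $m$ deviates from $m$ by more than $\sqrt{2mz}+z$ with probability at most $2e^{-z}$. Take $z=C\alpha\log N$ for a large constant $C$, and apply a union bound over $\alpha$ and the triples. By~\eqref{eq:one}, every nonempty $Z\cap F$ is covered, and $\alpha\le2\pi(Z\cap F)$. Put $\eta=3C\log N/L$. With probability at least $3/4$, the following holds for all triples, for $P\in\{P^+,P^-\}$ and for all $\beta\in(0,1]$:
\[
|\xi(P\cap F)/L-\pi(P\cap F)|\le\beta\,\pi(P\cap F)+(\eta/\beta)\,\pi(Z\cap F).
\]
Summing over the level sets $F=\{j:\mu_j\ge m\}$, $m=1,2,\dots$, gives
\[
|\hat\omega(P)-\omega(P)|\le\beta\,\omega(P)+(\eta/\beta)\,\omega(Z).
\]
In (a) we have $\hat\omega(P^+)=0$, so $\beta=1/2$ gives $\omega(P^+)\le4\eta\,\omega(Z)$. Choose $L$ so that $\eta=\eps/12$. In (b) we have $\hat\omega(P^+)\le\hat\omega(P^-)$, so $\beta=\sqrt\eta$ gives $\omega(P^+)-\omega(P^-)\le3\sqrt\eta\,\omega(Z)$. Choose $L$ so that $\eta=\eps^2/81$. In both cases~\eqref{eq:compare} applies.
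\end{proof}

\begin{figure}[t]
\begin{framed}
\begin{enumerate}[(1)]
\item Enumerate all sets $S$ of at most $s$ columns and all lists $R$ of at most $t$ rows. For each $r\in R$, also enumerate a weight as in Lemma~\ref{lem:samples}(b) and a set $I_r\subseteq S$ of size at most $k$. For each choice:
\begin{enumerate}[(a)]
\item Let $\theta=(w_j)_{j\in S}$ be real unknowns. For every row $i$ and every $I\subseteq S$ of size at most $k$, let $u_{i,I}(\theta)$ be the basic solution of $\ip u{w_j}=A_{ij}$, $j\in I$.
\item For every column $j$ and every sublist $J\subseteq R$ of size at most $k$, let $w_{j,J}(\theta)$ be the basic solution of $\ip{u_{r,I_r}(\theta)}w=A_{rj}$, $r\in J$.
\item Clear denominators in the Gram determinants of these systems and in all expressions $\ip{u_{i,I}}{w_{j,J}}-A_{ij}$. Compute a point in every sign condition of the resulting polynomials.
\item At each point where all $u_{r,I_r}$ are defined, give every column its best response to $R$. Then give every row $i$ a vector of least cost against these columns among its defined vectors $u_{i,I}$.
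\end{enumerate}
\item Return the cheapest solution found.
\end{enumerate}
\end{framed}
\caption{The algorithm for small instances.}\label{fig:alg}
\end{figure}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
We run the algorithm of Figure~\ref{fig:alg}. Let $(U^*,W^*)$ be optimal. Apply Lemma~\ref{lem:samples}(a) to the vectors $w_j^*$, with the rows of $A$ as targets and the $u^*_i$ as references. This gives a set $S$. At $\theta^*=(w^*_j)_{j\in S}$, there are then labels $I_i\subseteq S$ such that the vectors $u'_i=u_{i,I_i}(\theta^*)$ satisfy $\cost(U',W^*)\le(1+\eps)\OPT$.

Next apply Lemma~\ref{lem:samples}(b) to the vectors $u'_i$, with the columns of $A$ as targets and the $w_j^*$ as references. This gives a list $R$ whose best responses $W'$ satisfy $\cost(U',W')\le(1+\eps)^2\OPT$. Every row may choose $u'_i$ in Step (d), so that step, run at $\theta^*$, would cost at most this much. The signs in Step (c) determine which basic solutions are defined and which constraints they satisfy. The cost is thus the same at the computed point with the signs of $\theta^*$.

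Step (1) has $N^{O(s+kt)}$ choices. Each produces $N^{O(k)}$ polynomials of degree $O(k^2)$ in at most $ks$ variables. By Theorem~\ref{thm:signs}, the total time is $N^{O(kt+k^2s)}\poly(\tau)$, and $kt+k^2s=O(E\log N)$.
\end{proof}

A larger sample removes the factor $\log N$ from $s$ and $t$.

\thmdet*

\begin{proof}
We show that Lemma~\ref{lem:samples}(b) holds with $t=O(k^3\log(k/\eps)/\eps^2)$ if its conclusion is summed over the targets. This version serves for both steps of the preceding proof, with $s=t$, and gives time $(nk/\eps)^{O(k^2t)}\poly(\tau)$.

Keep the notation of the lemma. By~\eqref{eq:one}, $\mu_j\le2\omega(Z)$ for all $j\in Z$. Let $\Pi=\sum_j\pi_j\le k$, and draw $t$ independent indices from $\pi/\Pi$. Each draw of $j$ is listed with weight $\mu_j$ and adds $\Pi\mu_j/t$ to $\hat\omega_j$. For one target, let
\[
\Delta=\sup\frac{|\hat\omega(P)-\omega(P)|}{\omega(Z)}\qquad\text{over all $u$ with $Z\ne\emptyset$ and }P\in\{Z,P^+,P^-\}.
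\]
One draw contributes between $0$ and $2k/t$ to $\hat\omega(P)/\omega(Z)$. The sets $P$ have at most $3(2t+1)^k$ traces on the draws, and equal traces give proportional vectors of contributions. Symmetrization and the maximal inequality for finitely many Rademacher sums~\cite{BLM} give $\Ex\Delta\le\eta$, where $\eta=O(k\sqrt{k\log t/t})$.

Let $X$ be the error set of $y$. Resampling one draw changes $\Delta$ by at most $2k/t$, so $\Ex[\Delta\,\hat\omega(X)]\le(\eta+2k/t)\,\omega(X)$. The family of sets $Z$ is the same for all targets. Hence, with probability at least $1-2\eta$, all of them satisfy $\omega(Z)\le2\hat\omega(Z)$. In that case a minimizer $u$ has $\omega(Z)\le4\hat\omega(X)$, and
\[
\err(u)-\err(y)\le2\Delta\,\omega(Z)\le8\Delta\,\hat\omega(X).
\]
Summing over the targets and applying Markov's inequality proves the claim.
\end{proof}

\section{An efficient approximation scheme}\label{sec:kernel}

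\thmmain*

If $n<k/\eps$, this is Proposition~\ref{prop:small}, so assume $n\ge k/\eps$. In Phases 1--3, the columns have unit weight, the rows may be weighted, and $n$ bounds both total weights. Let $A_j$ be the $j$th column. Let $\dist(a,V)$ be the weighted Hamming distance from $a$ to a subspace $V$, and put $\cost(V)=\sum_j\dist(A_j,V)$.

\paragraph{Phase 1: Bounding the sensitivities.}

\begin{lemma}\label{lem:sens}
With $n_Rn_C\,\poly(k\log n)$ arithmetic operations, one can compute numbers $\sigma_j\ge1/n$ of sum $O(k^2\log n)$ with the following property. With probability at least $0.999$, we have $\dist(A_j,V)\le\sigma_j\cost(V)$ for all $j$ and all $V$ of dimension at most $k$.
\end{lemma}

\begin{proof}
Let $J$ be the set of columns that have no value yet, and let $q=100k$. A \emph{trial} draws a list $C$ of $q$ independent uniform columns from $J$. It then builds a basis of the rows of $A_C$ by repeatedly picking a row outside the current span, with probability proportional to its weight. For each $j\in J$, it finds the vector in the column span of $A_C$ that agrees with $A_j$ on the picked rows, and records its distance $r_j$ from $A_j$. For every $V$,
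\begin{equation}\label{eq:triangle}
\dist(A_j,V)\le r_j+\sum_{c\in C}\dist(A_c,V).
\end{equation}

Given $C$, we have $\Ex r_j\le(q+1)\dist(A_j,\mathrm{span}\,A_C)$, by the argument of Berman and Karpinski~\cite{BK02}. Indeed, let $X$ be the error set of a nearest vector in the span, and let $O_m$ be the set of rows available at the $m$th pick. If no pick is in $X$, we recover the nearest vector. Given the earlier picks, the $m$th is in $X$ with probability at most $\rho(X)/\rho(O_m)$. If it is the first pick in $X$, our vector differs from the nearest one only on $O_m$. Summing over $m\le q$ gives the bound.

Fix an optimal solution, and let $e_j$ be its cost in column $j$. Take $j$ uniform in $J$. By symmetry, $w_j^*$ is spanned by $(w^*_c)_{c\in C}$ except with probability $k/(q+1)\le0.01$. When it is spanned, $\dist(A_j,\mathrm{span}\,A_C)\le e_j+\sum_{c\in C}e_c$. By Markov's inequality,
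\[
\Pr[r_j>\Delta]\le0.02,\qquad\text{where }\Delta=100(q+1)^2\,\OPT/|J|.
\]
So at least half of the columns $j\in J$ individually satisfy $\Pr[r_j>\Delta]\le0.04$.

Run $O(\log n)$ trials, and let $\bar r_j$ be the median of the values $r_j$. By Chernoff bounds, two things hold with probability $1-1/\poly(n)$. At least half of the medians are at most $\Delta$, and for every $j$, a fresh trial has $r_j\le\bar r_j$ with probability at least $1/3$. For any $V$, the sum in~\eqref{eq:triangle} exceeds $4q\,\cost(V)/|J|$ with probability at most $1/4$. Considering a trial in which both bounds hold, we obtain
\[
\dist(A_j,V)\le\bar r_j+4q\,\cost(V)/|J|\qquad\text{for all $j\in J$ and all $V$.}
\]
Since $\OPT\le\cost(V)$, the value $\sigma_j=(100(q+1)^2+4q)/|J|$ is valid for the $\lceil|J|/2\rceil$ columns with the smallest medians. Remove these columns and repeat. There are $O(\log n)$ rounds, and each adds $O(k^2)$ to the sum.
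\end{proof}

An \emph{$L$-sample}, for $L\geq1$, keeps each $j$ independently with probability $p_j$ and gives it weight $1/p_j$. Here $p_j$ is $\min(1,L\sigma_j)$ rounded up to a power of two. Its expected size is $O(Lk^2\log n)$, and its expected total weight is at most $n$. If $\sum_j|g_j|\le G$ and $|g_j|\le\sigma_jG$ for all $j$, Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\Pr\Big[\Big|\sum_{j\text{ kept}}g_j/p_j-\sum_jg_j\Big|>\eps G\Big]\le2e^{-\eps^2L/3}.
\end{equation}

\paragraph{Phase 2: Computing responses.}

\begin{lemma}\label{lem:regress}
Fix vectors $v_j\in\R^k$ with positive integer weights of total at most $n$, and at most $n$ targets. With $n\,\poly(k\log n)$ arithmetic operations, one can compute a list of indices weighted by powers of two in $[1,n]$. With probability at least $0.99$, it has length $\poly(k\log n/\eps)$, and for every target the best response to it has error at most $1+\eps$ times the minimum.
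\end{lemma}

\begin{proof}
Replace weights by copies, and apply Lemma~\ref{lem:sens} to the matrix with columns $v_j$. Since $\dist(v_j,z^\perp)=[\ip z{v_j}\ne0]$, we get $\sigma_j|Z|\ge1$ whenever $j\in Z$. Take an optimal reference vector for each target. Each target has at most $(2n+1)^k$ triples $(Z,P^+,P^-)$. Apply~\eqref{eq:bern} to all of them, with $g=\mathbf 1_{P^+}-\mathbf 1_{P^-}$, $G=|Z|$, accuracy $\eps/3$ and $L=O(k\log n/\eps^2)$. Then~\eqref{eq:compare} applies to the best response.
\end{proof}

\paragraph{Phase 3: Reducing the number of columns.}

\begin{proposition}\label{prop:reduce}
With $n_Rn_C\,\poly(k\log n)$ arithmetic operations, one can compute a weighted set $T$ of columns such that, with probability at least $0.95$:
\begin{enumerate}[(1)]
\item $|T|\le\poly(k\log n/\eps)$, the total weight of $T$ is at most $100n$, and $\OPT(A_T)\le(1+\eps)\OPT(A)$.
\item Any solution for $A_T$ can be converted, with probability at least $0.95$, into a solution for $A$ whose cost is at most $1+O(\eps)$ times as large. This takes $n(k\log n/\eps)^{O(k)}$ arithmetic operations.
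\end{enumerate}
\end{proposition}

\begin{proof}
Let $t$ be the length bound of Lemma~\ref{lem:regress} for total weight $100n$. Call $U$ \emph{canonical} if all its rows are best responses to one list of at most $t$ columns of $A$. The list may carry any weights that are powers of two in $[1,100n]$, and any vectors in $\R^k$.

We count the vectors $(\dist(A_j,\mathrm{span}\,U))_j$ for canonical $U$. There are $n^{O(t)}$ weighted lists, and each leaves at most $kt$ real parameters. The labels chosen by the rows are determined by the signs of $n^{O(k)}$ polynomials of degree $O(k)$ in these parameters. Once the labels are fixed, each distance is attained by a basic solution on at most $k$ rows. All distances are then determined by the signs of $n^{O(k)}$ polynomials of degree $O(k^2)$. By Theorem~\ref{thm:signs}, there are $n^{O(k^2t)}$ distance vectors.

Let $T$ be an $L$-sample with $L=O(k^2t\log n/\eps^2)$. Markov's inequality bounds its size and weight. By Lemma~\ref{lem:sens},~\eqref{eq:bern} and a union bound,
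\[
(1-\eps)\cost(U)\le\cost_T(U)\le(1+\eps)\cost(U)
\]
for all canonical $U$ and for one fixed optimal $U^*$. This proves (1).

Given a solution $(U,W_T)$, apply Lemma~\ref{lem:regress} to the vectors of $W_T$, with the rows of $A_T$ as targets. The best responses form a canonical matrix $U'$, so
\[
(1-\eps)\cost(U')\le\cost_T(U',W_T)\le(1+\eps)\cost_T(U,W_T).
\]
Apply Lemma~\ref{lem:regress} again to the rows of $U'$, with the columns of $A$ as targets. This yields $W'$ with $\cost(U',W')\le(1+\eps)\cost(U')$.
\end{proof}

\paragraph{Phase 4: Solving and lifting.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:reduce} to $A$, and then to the transpose of $A_T$, with $100n$ in place of $n$. The result is a weighted instance to which Proposition~\ref{prop:small} applies with $N=\poly(k\log n/\eps)$. Solve it, and convert the solution back twice. With probability at least $0.8$, this gives a $(1+O(\eps))$-approximation, and we rescale $\eps$.

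The two reductions take time $n_Rn_C\,\poly(k\log n)\poly(\tau)$. The remaining steps, including arithmetic in the number field, take time $n\,2^{O(E\log^2N)}\poly(\tau)$. If $\log n\le(k/\eps)^4$, then $\log N=O(\log(k/\eps))$. Otherwise $E\le2(\log n)^{3/4}$ and $\log N=O(\log\log n)$, so $2^{O(E\log^2N)}=n^{o(1)}$.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

\thmhard*

We start from quasilinear PCPs, combined with standard linear-size reductions.

\begin{theorem}[\cite{Din,PY}]\label{thm:pcp}
There are constants $\gamma,\Delta>0$ such that a 3-CNF formula $\varphi$ with $M$ clauses can be transformed in polynomial time into either of the following.
\begin{enumerate}[(i)]
\item A 3-CNF formula with $M\,\polylog M$ clauses and at most $\Delta$ occurrences per variable. It is satisfiable if $\varphi$ is. Otherwise, every assignment violates at least a $\gamma$ fraction of its clauses.
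\item A graph with $m=M\,\polylog M$ edges and degrees in $[1,\Delta]$, and an integer $s$. The maximum cut is at least $s$ if $\varphi$ is satisfiable, and at most $s-\gamma m$ otherwise.
\end{enumerate}
\end{theorem}

\subsection{An intermediate problem}
An \emph{offset instance} has $n_0$ rows, each with an unknown $X_i\in\R^{K'}$. It also has $D\geq1$ partitions of the rows, with $g$ parts in total, and $n_1$ \emph{tests}. Test $j$ has an integer vector $p_j$ and is either plain or attached to one partition.
\begin{itemize}
\item A plain test takes the value $B_{ij}=\ip{X_i}{p_j}$ on row $i$.
\item An attached test has a real unknown $Y_{j,I}$ for each part $I$ of its partition. It takes the value $B_{ij}=\ip{X_i}{p_j}-Y_{j,I}$ on rows $i\in I$.
\end{itemize}
Each pair $(i,j)$ has a nonnegative dyadic \emph{reward} function $\nu_{ij}$, supported on $\{-1,0,\dots,7\}$ and of total mass at most $1$. We write $\val$ for the maximum of the average of $\nu_{ij}(B_{ij})$, and call $K'+g$ the \emph{rank} of the instance. A reduction has \emph{gap} $\Gamma$ if it also outputs a number $v\geq0$ such that, with probability at least $0.9$, $\val\ge v$ when $\varphi$ is satisfiable and $\val\le v-\Gamma$ otherwise.

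\begin{lemma}\label{lem:offset}
Given an offset instance of rank at most $k$ and $\delta>0$, one can compute an integer matrix $A$ and numbers $Z>0$ and $\beta\le D+1$ such that $|\OPT(A)/Z-(\beta-\val)|\le\delta$ with probability at least $0.9$. The time is polynomial in the input size, $k$ and $1/\delta$.
\end{lemma}

Taking $\delta=\Gamma/4$, a $(1+\eps)$-approximation detects a gap $\Gamma$ whenever $\eps\le\Gamma/(4D+8)$.

\begin{proof}
\emph{Step 1: Allowing all offsets.} Let $P$ have rows $p_j$, and let $Q$ be the incidence matrix of rows and parts. Then $B=XP^T-QY^T$, subject to the restriction that $Y_{j,I}=0$ unless test $j$ is attached to the partition of $I$. Call the entries so restricted \emph{forbidden}. For each part $I$, add $|I|$ \emph{reference rows} whose row in $Q$ is the unit vector $e_I$. In column $j$, they earn reward $1$ for the value $0$ if $Y_{j,I}$ is forbidden, and they earn nothing otherwise. Now drop the restriction on $Y$.

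We claim that the maximum total reward is $Z_0+n_0n_1\val$, where $Z_0$ is the sum of $|I|$ over the forbidden entries $Y_{j,I}$. This is attained by giving the reference rows $X_i=0$. Conversely, we may assume that all reference rows of $I$ have the same vector $M_I$. Let $M$ have rows $M_I$. Replacing $X$ by $X-QM$ and $Y^T$ by $Y^T-MP^T$ preserves $B$ and makes these vectors zero. Resetting a nonzero forbidden $Y_{j,I}$ to zero now gains $|I|$ on the reference rows and loses at most $|I|$ elsewhere. The claim follows.

\emph{Step 2: Turning rewards into entries.} There are now $n_0'=(D+1)n_0$ rows. Repeat every row and test $H$ times, and update $P$ and $Q$ accordingly. The maximum total reward is multiplied by exactly $H^2$, as one sees by selecting a random copy of each row and test. Let $\mathcal L$ be the linear space of all matrices $XP^T-QY^T$. Its dimension is at most $kH(n_0'+n_1)$.

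Draw a matrix $A_0$ with independent entries. The entry $(i,j)$ equals $a$ with probability $\nu_{ij}(a)$, and with the remaining probability it is uniform in $\{8,\dots,H+7\}$. A fixed $B$ matches it with probability within $1/H$ of $\nu_{ij}(B_{ij})$. The equations $B_{ij}=a$, for $-1\le a\le H+7$, have at most $(Hn_0'n_1)^{O(\dim\mathcal L)}$ patterns on $\mathcal L$, whereas $A_0$ has $H^2n_0'n_1$ entries. Put $Z=H^2n_0n_1$. For a sufficiently large polynomial $H$, Hoeffding's inequality and a union bound show that, with probability at least $0.9$, every $B\in\mathcal L$ matches a number of entries within $\delta Z$ of its total reward. Hence $\min_{B\in\mathcal L}\|A_0-B\|_0$ is within $\delta Z$ of $Z(\beta-\val)$, where $\beta=D+1-Z_0/(n_0n_1)$.

\emph{Step 3: Forcing $B\in\mathcal L$.} Let $r=k-\rk P-\rk Q\ge0$, and let
\[
\mathcal M(B)=\begin{pmatrix}I_r&0&0\\0&0&P^T\\0&Q&B\end{pmatrix}.
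\]
Then $\rk\,\mathcal M(B)\le k$ if and only if $B\in\mathcal L$ (see~\cite{Rot}). To check this, change bases so that $P$ and $Q$ are identity matrices padded with zeros. The rank is then $k$ plus the rank of the corner of $B$ that meets neither identity block, and $\mathcal L$ consists of the matrices in which this corner vanishes.

Let $m_0$ be the number of entries of $A_0$. Obtain $A$ from $\mathcal M(A_0)$ by repeating each row and column outside those of $A_0$ exactly $m_0+1$ times. Every $B\in\mathcal L$ gives a solution of cost $\|A_0-B\|_0\le m_0$. Conversely, a solution of cost at most $m_0$ leaves one copy of each repeated row and column unchanged, so it contains $\mathcal M(B)$ for some $B\in\mathcal L$. Thus $\OPT(A)=\min_{B\in\mathcal L}\|A_0-B\|_0$.
\end{proof}

\subsection{Distributing a formula over the rows}
The next lemma is a routing argument of a kind familiar from short PCPs~\cite{PS}.

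\begin{lemma}\label{lem:cube}
Let $\kappa<2^d$ be a power of two, and let $n_0=2^d/\kappa$. A formula as in Theorem~\ref{thm:pcp}(i) with at most $2^d/3$ clauses can be transformed in time $2^{O(d)}$ into the following system. Each row $i\in\{0,1\}^{\log n_0}$ has $K$ Boolean variables $x_{i,a}$, where $\kappa\le K=O(\kappa d)$, and there are two kinds of constraints.
\begin{itemize}
\item \emph{Local constraints.} There is a common list of triples in $[K]^3$, with each coordinate in $d^{O(1)}$ triples. Every row has its own predicate on each triple.
\item \emph{Cross constraints.} For each direction $e\in[\log n_0]$ there is a nonempty $C_e\subseteq[K]$, and $x_{i,a}=x_{i\oplus e,a}$ is required for all $i$ and all $a\in C_e$. Here $i\oplus e$ is $i$ with bit $e$ flipped.
\end{itemize}
If $\varphi$ is satisfiable, so is the system. Otherwise, every assignment violates a $d^{-O(1)}$ fraction of the local constraints, or of the cross constraints in some direction.
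\end{lemma}

\begin{proof}
By taking disjoint copies, assume that there are between $2^d/6$ and $2^d/3$ clauses. Place at most one variable and one clause at each vertex of $\{0,1\}^d$. The variable--clause incidences split into $O(1)$ matchings. Bene\v s routing realizes any permutation of the cube by walks that traverse each edge at most four times in total~\cite[Section~3.2]{Lei}. We can thus join each clause to its variables by walks that use each edge $O(1)$ times.

Give each vertex one Boolean register for its variable, and $O(1)$ registers for each direction. Require the registers of a direction to agree across every edge in that direction. Assign a separate register to each traversal of an edge. Along each walk, equate consecutive registers at their common vertex, starting from the register of the variable. Each clause reads the last registers of its walks. A satisfying assignment extends to all registers, with unused ones set to zero. Conversely, every clause falsified by the variable registers accounts for a different violated constraint. So $\Omega(2^d)$ constraints fail when $\varphi$ is unsatisfiable.

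Write a vertex as $(i,a)$ with $a\in\{0,1\}^{\log\kappa}$, and let row $i$ hold all registers of the vertices $(i,\cdot)$. The edges that change $i$ give the cross constraints. Every other constraint involves at most three registers at equal or adjacent vertices of one row. List all such triples, and let each predicate be the conjunction of the constraints assigned to its triple. This loses only a factor $d^{O(1)}$.
\end{proof}

\begin{proposition}\label{prop:gadgets}
Let $\kappa,h\ge2$ be powers of two, and let $2^d$ be either $2\kappa^2h^2$ or $2\kappa^3h$. A formula as in Theorem~\ref{thm:pcp}(i) with at most $2^d/3$ clauses reduces, in randomized time $2^{O(d)}$, to an offset instance with at most $d$ partitions, rank $\kappa d^{O(1)}$ and gap $1/(hd^{O(1)})$.
\end{proposition}

The two cases share the following setup. Apply Lemma~\ref{lem:cube}, and let the first $K$ coordinates of $X_i$ be a real vector $x_i$. For each direction $e$, form a partition by dividing the pairs $\{i,i\oplus e\}$ equally into $\kappa$ parts. The tests come in $O(d^2)$ \emph{families}. We repeat each family until all their sizes agree within a factor of two, so each carries an $\Omega(d^{-2})$ share of the objective. To \emph{require} that a value lie in a set means to give reward $1/8$ to each element of that set. Where nothing is specified, the reward is zero.

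Two plain families are always present. The first requires $x_{i,a}\in\{0,1\}$ for every $a$. The second requires, for each triple $(a,a',a'')$, that $x_{i,a}+2x_{i,a'}+4x_{i,a''}$ encode a pattern accepted by the predicate of row $i$. A satisfying assignment meets all these requirements.

For soundness, round an arbitrary solution to $\bar x_{i,a}=\lfloor x_{i,a}\rfloor\bmod2$. If $\bar x$ violates a local constraint, then either its test fails or one of its coordinates is not Boolean. Violating a $d^{-O(1)}$ fraction of the local constraints therefore loses $d^{-O(1)}$ in value. It remains to add families that are at their maximum on satisfying assignments, and that lose $1/(hd^{O(1)})$ when $\bar x$ violates a $d^{-O(1)}$ fraction of the cross constraints in some direction.

\subsection{The term \texorpdfstring{$k^2/\eps^2$}{k\^{}2/eps\^{}2}}
For $b\in[-1,1]$, let $\nu^b$ give reward $(1+b)/4$ to $0$, and reward $(1-b)/4$ to each of $\pm1$. Write $\chi(x)=(-1)^{\lfloor x\rfloor}$. For all real $x,y$,
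\begin{equation}\label{eq:xor}
\nu^b(x-y)\le\tfrac14\big(1+b\,\chi(x)\chi(y)\big),\qquad\text{with equality if }x,y\in\{0,1\}.
\end{equation}
Let $\sigma_1,\sigma_2,\dots$ be independent, each the average of two independent uniform signs, and put $\phi(s)=\Ex|\sigma_1+\dots+\sigma_s|$. Then
\begin{equation}\label{eq:phi}
\phi(s+1)-\phi(s)=\tfrac12\Pr[\sigma_1+\dots+\sigma_s=0]=\tfrac12\tbinom{2s}{s}4^{-s}\ge\frac1{4\sqrt{s+1}}.
\end{equation}
Let $\Sigma_m$ be a list of $\poly(m/\delta)$ independent copies of $(\sigma_1,\dots,\sigma_m)$. By Hoeffding's inequality, with probability at least $0.9$, the average of $|\ip\sigma z|$ over $\sigma\in\Sigma_m$ is within $\delta$ of $\phi(\|z\|_0)$ for all $z\in\{0,\pm1\}^m$. We take $\delta$ much smaller than the desired gap, and absorb it into $v$ and $\Gamma$.

\paragraph{Construction.} Let $2^d=2\kappa^2h^2$, so that each part has $h^2$ pairs, and take $X_i=x_i$. For each direction $e$, add a family of tests $(a,\sigma)\in C_e\times\Sigma_{h^2}$ attached to its partition. The test evaluates $x_{i,a}-Y_{j,I}$. On both rows of the $f$th pair of each part, its reward is $\nu^{\sigma_f}$.

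\paragraph{Completeness and soundness.} Fix $a$ and a part. For its $f$th pair $\{i,i'\}$, put $z_f=(\chi(x_{i,a})+\chi(x_{i',a}))/2$. By~\eqref{eq:xor}, the average reward of test $(a,\sigma)$ on this part is at most $\frac14+|\ip\sigma z|/(4h^2)$. For Boolean $x$, equality is attained by an offset in $\{0,1\}$. Up to $\delta$, the average of this bound over $\sigma$ is
\[
\frac14+\frac{\phi(\|z\|_0)}{4h^2}.
\]
Here $\|z\|_0$ counts the pairs on which $\bar x$ satisfies the cross constraint. A satisfying assignment achieves the maximum, with $\|z\|_0=h^2$. By~\eqref{eq:phi}, violating a fraction $\alpha$ of the cross constraints loses at least $\alpha/(16h)$ in this family. This proves the first case of Proposition~\ref{prop:gadgets}.

\medskip
The same test also handles small ranks.

\begin{lemma}\label{lem:ranktwo}
A graph as in Theorem~\ref{thm:pcp}(ii) reduces to an offset instance with one partition, rank $2$ and gap $\Omega(1/\sqrt m)$.
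\end{lemma}

\begin{proof}
Assume that $\Delta$ is a power of two, and orient the edges. The rows are the $n_0\le2m$ vertices. Each has one unknown $x_i$, and they all form a single part. For each $\sigma\in\Sigma_m$, add a test $x_i-Y_\sigma$ with reward $\nu^{b_i}$. Here $\Delta b_i$ is the sum of $\sigma_f$ over the edges leaving $i$, minus the sum over the edges entering $i$. Then $\sum_ib_i\chi(x_i)=2\ip\sigma z/\Delta$, where $z\in\{0,\pm1\}^m$ has as its support the cut defined by the signs $\chi(x_i)$. By~\eqref{eq:xor}, the value is $\frac14+\phi(\text{maximum cut})/(2\Delta n_0)$, up to $\delta$. Now apply~\eqref{eq:phi}.
\end{proof}

\subsection{The term \texorpdfstring{$k^3/\eps$}{k\^{}3/eps}}
Let $2^d=2\kappa^3h$, so that each part has $\kappa h$ pairs. Divide each part into $h$ \emph{groups} of $\kappa$ pairs. Give the pairs of a group distinct \emph{addresses} in $\{0,1\}^{\log\kappa}$.

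Choose a prime $q\in[4K,8K]$, and let $G$ be the $q\times K$ integer matrix with $G_{r,a}=r^{a-1}\bmod q$. Any $K$ of its rows are independent modulo $q$, and hence over $\R$. So $Gz$ has fewer than $K$ zeros for every real $z\ne0$. When applying $G$ to a shorter vector, we pad that vector with zeros. Put
\[
\lambda=\lceil\log(Kq)\rceil,\qquad H_0=K!\,2^{\lambda K},\qquad\Lambda=2H_0^2+1,\qquad f_e(x)=\sum_{a\in C_e}\Lambda^ax_a .
\]
The \emph{fingerprint} $f_e$ has coefficients of bitsize $\poly(K)$.

\paragraph{Construction.} Besides $x$, each row has unknowns $z_{r,l}$ for $r\in[q]$ and $0\le l<\lambda$. It also has vectors $V^{e,l}\in\R^{\kappa/2^l}$ for every direction $e$ and $0\le l\le\log\kappa$. This makes $\kappa d^{O(1)}$ coordinates. Add the following families, of which only the last kind is attached.
\begin{enumerate}[(1)]
\item One family requires $z_{r,l}\in\{0,1\}$ and $(Gx)_r-\sum_l2^lz_{r,l}=0$, for all $r$ and $l$.
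\item For each $e$ and each $l\ge1$, one family has tests $(b,r)\in\{0,1\}\times[q]$. Let $V'$ be the half of $V^{e,l-1}$ selected by $b$. The test requires $(G(V^{e,l}-V'))_r=0$ of those rows whose address in direction $e$ has $l$th bit $b$.
\item For each $e$, a family with a single test requires $V^{e,\log\kappa}-f_e(x)=0$.
\item For each $e$, one family has tests $j=(c,r)\in[h]\times[q]$, attached to the partition of $e$. The test requires $(GV^{e,0})_r-Y_{j,I}=0$ of the rows in the $c$th group of each part $I$.
\end{enumerate}

\paragraph{Completeness.} Take a satisfying assignment, and let the $z_{r,l}$ be the binary digits of $(Gx)_r$. The two rows of a pair have the same fingerprint. Let $V^{e,0}$ list the $\kappa$ fingerprints of the row's group in order of address, and obtain the $V^{e,l}$ by halving according to the row's own address. All rows of a group share $V^{e,0}$, so the offsets in (4) can be chosen to fit. Every requirement holds.

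\paragraph{Soundness.} Call a row \emph{sound} if, in each of these families, it fails less than a $1/(4\lambda+4)$ fraction of the requirements imposed on it. We claim that two sound rows $i$ and $i'=i\oplus e$ agree on $C_e$.

Both rows meet the requirement in (4) for more than $q/2\ge K$ common values of $r$. Their vectors $V^{e,0}$ are therefore equal. By the same property of $G$, all the vector equations in (2) hold exactly on both rows. So does the equation in (3). The rows have the same address, so $f_e(x_i)=f_e(x_{i'})$.

Next, a sound row fails fewer than $q/4$ of the $q(\lambda+1)$ requirements in (1). Thus $(Gx)_r$ is an integer in $[0,2^\lambda)$ for at least $K$ values of $r$. By Cramer's rule, its vector $x$ is rational, with numerators and a common denominator bounded by $H_0$ in absolute value. Some nonzero multiple $y$ of $x_i-x_{i'}$ is therefore an integer vector with $|y_a|\le2H_0^2<\Lambda$. We have $\sum_{a\in C_e}\Lambda^ay_a=0$. The first nonzero $y_a$ in this sum would be divisible by $\Lambda$, so there is none. This proves the claim.

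Consequently, if $\bar x$ violates a $d^{-O(1)}$ fraction of the cross constraints in direction $e$, then a $d^{-O(1)}$ fraction of the rows are not sound. In each family, at least a $1/h$ fraction of the tests impose a requirement on any given row. A row that is not sound thus loses at least $1/(32(\lambda+1)h)$ of average reward in some family. Since $\lambda=O(d)$, the value drops by $1/(hd^{O(1)})$. This completes the proof of Proposition~\ref{prop:gadgets}.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $L=\log(k/\eps)\ge2$, and let $b$ be a sufficiently large constant. We take $c$ sufficiently large in terms of $b$.

Suppose first that $k\ge2L^b$. Let $\kappa$ and $h$ be the largest powers of two with $\kappa\le k/L^b$ and $h\le1/(\eps L^b)$. Let $2^d$ be the larger of $2\kappa^2h^2$ and $2\kappa^3h$. Then $d=O(L)$ and $2^d\ge E/L^{O(b)}$. Theorem~\ref{thm:pcp}(i) turns a formula with at most $E/L^c$ clauses into one with at most $2^d/3$ clauses. Proposition~\ref{prop:gadgets} then gives an offset instance of rank at most $k$ and gap at least $(4d+8)\eps$. Lemma~\ref{lem:offset} finishes the reduction.

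If $k<2L^b$, then $E\le L^{O(b)}/\eps^2$. Theorem~\ref{thm:pcp}(ii) gives a graph with at most $1/(\eps^2L^b)$ edges. Lemma~\ref{lem:ranktwo} turns it into an instance of rank $2\le k$ and gap at least $12\eps$, and Lemma~\ref{lem:offset} applies again. All steps take time $\poly(k/\eps)$.
\end{proof}

\end{document}
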